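\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bD}{\mathbf{D}}

\title{A non-classification theorem for \\
minimal amenable equivalence relations on Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no analytic invariant classifies minimal amenable \'etale
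equivalence relations on a Cantor set up to orbit equivalence.
This holds already for uniquely ergodic, almost finite relations
obtained by enlarging one fixed AF relation along a closed thin set.
They all have the same Giordano--Putnam--Skau invariant,
yet they fall into continuum many orbit equivalence classes,
and one of these classes is not analytic.
In particular, the AF hypothesis in the absorption theorem of \cite{M1}
cannot be weakened to amenability.
\end{abstract}

\section{Introduction}

Two equivalence relations on Cantor sets are orbit equivalent
if some homeomorphism carries one onto the other.
Minimal AF relations and minimal $\Z$-actions were classified
in \cite{GPS1} by an ordered group $D_m$,
which is determined by the invariant probability measures.
The classification was extended to $\Z^2$-actions in \cite{GMPS1}
and to $\Z^d$-actions in \cite{GMPS3}.
Both extensions rest on absorption theorems
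(\cite{GPS2}, \cite{GMPS2}, \cite{M1}; see also \cite{Me}).
Matui's version \cite[Theorem 3.2]{M1} says that
if $R$ is a minimal AF relation, $Y$ is closed, $R$-\'etale and $R$-thin,
and $Q$ is an AF \'etale extension of $R|Y$,
then $R\vee Q$ is orbit equivalent to $R$.

The model for this program is the theorem of Connes, Feldman and Weiss
\cite{CFW}, by which amenability is all that is needed in ergodic theory.
One therefore wants to know whether the classification extends to
all minimal amenable \'etale relations with an invariant measure,
perhaps after $D_m$ is supplemented by further invariants.
The evidence has been positive.
The Borel analogue is known for many groups and graphs
(\cite{GJ}, \cite{SS}, \cite{CJMST}, \cite{GMRS}),
and Elliott and Niu \cite{EN} have classified these relations
up to a weaker, uniform measure-theoretic equivalence.

We show that no such extension exists.
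Given non-empty closed sets $F_1,F_2,\dots\subset\{0,1\}^\N$,
we construct a uniquely ergodic minimal AF relation $R$ and,
for each $J\subset\N$, an amenable and almost finite \'etale relation
$R_J=R\vee Q_J$, where $Q_J$ lives on a closed thin set.
The main result (Theorem \ref{main}) is that
\[
R_J\text{ and }R_{J'}\text{ are orbit equivalent}
\quad\Longleftrightarrow\quad
\bigcup_{j\in J}F_j=\bigcup_{j\in J'}F_j.
\]
Only $R_\emptyset=R$ is orbit equivalent to an AF relation.
For a suitable sequence $(F_j)$ the right-hand condition is not analytic.
So no Borel assignment of dimension groups, homology groups or
separable $C^*$-algebras can give a complete invariant
(Corollary \ref{cor}).
We do not realize the $R_J$ by free actions of amenable groups.
Whether every free minimal action of such a group
is orbit equivalent to a $\Z$-action is not settled here.

Here is an outline.
An AF relation provides partitions of any graph inside it into bounded parts,
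each edge being cut only finitely often.
By compactness this finiteness is measured by an ordinal.
The transfer theorem of Section 2 replaces a graph $\Gamma$
by a graph $\Gamma'$ of bounded degree.
If the edges of $\Gamma'$ are cut by few of $K$ given partitions,
then $\Gamma$ is covered, in a homological sense, by $K$ sets,
each of which avoids the cuts of one partition.
The point is that $K$ is much smaller than the dimension involved:
a Gaussian cloud in $\R^D$ of width $\sqrt D$ in each coordinate is nearly
invariant under steps that move all coordinates,
but is crossed in about $\sqrt D$ such steps.
In Section 3 we iterate this along a descent through the ordinals.
The graphs remain amenable because they are heavily subdivided.
In Section 4 we install the graphs on a thin set.
Orbit equivalences are produced there, as in \cite{M1},
from infinitely many replicas and the extension lemma of \cite{GPS2}.

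Several tools are borrowed.
Lemma \ref{clock} is the clustering of \cite{MPX}.
Lemmas \ref{reduce} and \ref{overlap} are inspired by
Gromov's filling and overlap theorems \cite{G1}, \cite{G2},
and the second uses Razborov's closure \cite{Ra}.
Lemma \ref{riesz} is the Morse theory of $p$-convex functions \cite{HL},
and Lemma \ref{sample} is a weighted form of \cite{AR}.
Rotating Gaussian vectors is the method of Maurey and Pisier \cite{P}.
The induction in Section 3 is modelled on the repeated averages of \cite{AMT}.

We now fix terminology.
As in \cite{M1}, $R[A]$ is the saturation of $A$, $R|A$ is the restriction,
and $R\vee Q$ is the relation generated by $R$ and $Q$.
A closed set is $R$-thin if it is null for all $R$-invariant probability measures.
An AF relation is an increasing union of compact open subrelations,
and a relation is affable if it is orbit equivalent to an AF relation.
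An \'etale relation $R$ is amenable if, for each compact $C\subset R$ and $\ep>0$,
there is a continuous compactly supported family of probability measures
$m_x$ on $R[x]$ with $\|m_x-m_y\|_1<\ep$ for $(x,y)\in C$.
It is almost finite \cite{M2} if, for each such $C$ and $\ep$,
there is a compact open subrelation each of whose classes $A$
has fewer than $\ep|A|$ $C$-neighbours outside $A$.

Chains have coefficients in $\Z/2$.
Chain maps between chain complexes of spaces preserve the augmentation.
We write $\Delta(W)$ for the full simplex on a set $W$,
and a list of vertices with a repetition is the zero chain.
The complex of cliques of a graph $\Gamma$ is $\Cl\Gamma$.
Cell complexes are finite and regular, with products of simplices as cells.
We use acyclic carriers freely.
A partition of the vertices of a graph cuts an edge if it separates its ends.
It is bounded if its parts are connected and of bounded size.

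\begin{df}
A pseudometric $\delta:V\times V\to[0,\infty]$ is admissible
if $e^{-\lambda\delta}$ is a positive definite kernel for every $\lambda>0$.
\end{df}

For a partition $P$, the pseudometric $\delta_P$,
equal to $0$ within parts and to $\infty$ otherwise, is admissible.
If $\delta_1,\dots,\delta_K$ are admissible, then by Schoenberg's theorem
so is every positive multiple of $\sum_m(1-e^{-\delta_m})$.
The next lemma will be used in Section 2.

\begin{lem}\label{clock}
Let $(W,d)$ be a pseudometric space with at most $n$ points and finite distances.
Let $b>0$ and $\Lambda\geq1$.
There is a random map $\pi:W\to W$ which moves points by at most
$4\Lambda b\log(2n)$, such that $\E\,\Lambda^{|\pi(B)|-1}\leq4$
for every $B\subset W$ of diameter at most $b$.
\end{lem}
\begin{proof}
Take independent exponential variables $T_u$ ($u\in W$) of mean $4\Lambda b$,
and let $\pi(w)$ maximize $T_u-d(u,w)$.
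Then $d(w,\pi(w))\leq\max T_u$.
Fix $w_0\in B$.
If $|\pi(B)|>k$, the $k+1$ largest numbers $T_u-d(u,w_0)$
lie in an interval of length $2b$.
Condition on the least of them and on the indices of the other $k$.
By lack of memory, the probability is at most $(2\Lambda)^{-k}$.
Hence the expectation is at most $2$.
Finally condition on $\max T_u\leq4\Lambda b\log(2n)$,
an event of probability at least $1/2$.
\end{proof}

\section{A transfer theorem}

Let $d_1,\dots,d_q$ be pseudometrics on a finite set $V$.
Put $\tilde V=\{1,\dots,q\}\times V$ and call the first coordinate the colour.
Points of colour $i$ have distance $d_i$,
and points of different colours have infinite distance.
A $b$-box is a subset of $\tilde V$ whose colour classes have diameter at most $b$.

Let $\rho$ map $V$ to the vertices of a graph $\Gamma$.
A $(b,C)$-state over $\Gamma$ for $(d_i)$ is a chain map
$\psi:C_*(\Cl\Gamma)\to C_*(\Delta(\tilde V))$ such that,
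for each clique $c$, every simplex of $\psi(c)$ is a $b$-box and
each of its vertices $(i,v)$ has $\rho(v)$ within distance $C$ of $c$.
Put $K(D)=\lfloor D^{0.9}\rfloor$.
This section is devoted to the following theorem.

\begin{thm}\label{transfer}
For each $q\in\N$ there are $p=p(q)$ and $D_0(q)$ with the following property.
Let $D\geq D_0(q)$ be odd and let $\Gamma$ be a finite graph
of degree at most $\Delta$.
Then there are a finite graph $\Gamma'$ and a map $\pr:\Gamma'\to\Gamma$
of vertices which satisfy the following.
\begin{enumerate}
\item $\Gamma'$ has degree at most $(p+1)4^{p+1}$.
\item $\pr$ is $6$-Lipschitz, and its fibres are bounded in terms of $q,D,\Delta$.
\item For $1\leq n\leq\log D$ there are $n$ partitions of $\Gamma'$,
with parts of size at most $2^{n(p+1)}$,
such that each edge is cut by at most $p+1$ of them.
\item If $C\geq1$ and $D$ is large enough in terms of $q$ and $C$,
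there is $C'=C'(q,C,D,\Delta)$ as follows.
Let $\rho:V\to\Gamma'$ have fibres of size at most $C$.
Let $\delta_{i,m}$ ($1\leq i\leq q$, $1\leq m\leq K(D)$) be admissible
pseudometrics on $V$, and put $d_i=\sum_m(1-e^{-\delta_{i,m}})$.
If there is a $(C\log D,C)$-state over $\Gamma'$ for $(d_i)$,
then there is a $(C',C')$-state over $\Gamma$, relative to $\pr\circ\rho$,
for the $qK(D)$ pseudometrics $\delta_{i,m}$.
\end{enumerate}
\end{thm}

We need four lemmas. In them the $d_i$ are finite.
For a cell $c$ of a complex $\cX$, put
\begin{equation}\label{collar}
\operatorname{col}(c)=\sum c_0\times[c_0,c_1,\dots,c_u],
\end{equation}
summed over the flags $c_0<\dots<c_u=c$ with $\dim c_k=\dim c_0+k$.
This is a chain map into the product of $\cX$ with its barycentric subdivision.
Indeed, in the boundary, the terms from $\partial c_0$ cancel those omitting $c_0$,
the terms omitting a middle cell cancel in pairs,
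and those omitting $c_u$ give $\operatorname{col}(\partial c)$.

\begin{lem}\label{reduce}
For $q,s\in\N$ there is a constant $\kappa$ with the following property.
Let $\dim\cX\leq s$ and let $\psi:C_*(\cX)\to C_*(\Delta(\tilde V))$ be a chain map.
Let $W(c)$ be the set of vertices used by $\psi$ on the faces of $c$,
and assume $|W(c)|\leq n$.
Let $j>q$ and $\Lambda\geq\kappa$.
Suppose that each simplex of $\psi(c)$ lies in a member of a family $\cB(c)$
of $b$-boxes in $W(c)$, and that
\[
|\cB(c)|\leq\Lambda^{\dim c-q}\qquad\text{whenever }\dim c\geq j.
\]
Then there is a chain map $\tilde\psi$ such that each simplex of $\tilde\psi(c)$
lies in $W(c)$ and in the $4\Lambda b\log(2n)$-neighbourhood of a single box
of $\cB(c_0)$, for some face $c_0$ of $c$ with $\dim c_0<j$.
\end{lem}
\begin{proof}
For a colour-preserving map $\pi$ and a box $B$, let $e(\pi,B)$ be the sum of
$|\pi(B_i)|-1$ over the non-empty colour classes $B_i$ of $B$.
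Apply Lemma \ref{clock} independently to each colour of $W(c)$.
This gives a random $\pi_c:W(c)\to W(c)$ with $\E\,\Lambda^{e(\pi_c,B)}\leq4^q$
for every $b$-box $B\subset W(c)$.
The number of flags ending at $c$ is bounded in terms of $s$.
By Markov's inequality and induction on $\dim c$, we can therefore fix
the maps $\pi_c$ so that every flag satisfies
\begin{equation}\label{potential}
\sum_{B\in\cB(c_0)}\Lambda^{e(\pi_{c_0},B)+\dots+e(\pi_{c_u},B)}
<\kappa\max\{1,|\cB(c_0)|\},
\end{equation}
with $\kappa$ depending only on $q$ and $s$.

Order $\tilde V$ so that each colour is an interval.
For a simplex $v_0<\dots<v_l$ and maps $\pi_0,\dots,\pi_u$, the usual prism is
\[
\sum_{0\leq k_1\leq\dots\leq k_u\leq l}
[\pi_0v_0,\dots,\pi_0v_{k_1},\ \pi_1v_{k_1},\dots,\pi_1v_{k_2},\ \dots,\
\pi_uv_{k_u},\dots,\pi_uv_l].
\]
Define $\tilde\psi(c)$ by replacing each term of \eqref{collar}
with the prism of $\psi(c_0)$ and $\pi_{c_0},\dots,\pi_{c_u}$.
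This is a chain map.
Suppose that a simplex of $\psi(c_0)$, contained in $B$, gives a non-zero term.
Each $\pi_{c_k}$ is injective on its segment,
and at most $q-1$ of the pairs $v_{h-1},v_h$ change colour.
So the exponent for $B$ in \eqref{potential} is at least $\dim c_0-q+1$.
This is impossible if $\dim c_0\geq j$.
\end{proof}

\begin{lem}\label{overlap}
For $q,j\geq1$ and $t\geq2$ there is $N$ with the following property.
Write $[N]=\{1,\dots,N\}$.
Let $\psi:C_*(\cX\times\Delta([N]))\to C_*(\Delta(\tilde V))$ be a chain map
and let $r>0$.
For non-empty $\sigma\subset[N]$ with $|\sigma|\leq j$,
let $A(c,\sigma)\subset\tilde V$ be increasing in $c$.
Say that $(c,\sigma)$ sees a set if the set lies in the $r$-ball
about a point of $A(c,\sigma)$.
Suppose that each colour class of each simplex of $\psi(c\times\sigma)$
is seen by some $(c,\sigma')$ with $\sigma'\subset\sigma$, $|\sigma'|\leq j$.

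Then there is a chain map $\psi':C_*(\cX)\to C_*(\Delta(\tilde V))$ such that
each colour class of each simplex of $\psi'(c)$ is seen by $(c,\sigma)$
for $t$ pairwise disjoint sets $\sigma$.
Moreover $\psi'(c)$ uses only vertices which $\psi$ uses over $c\times\Delta([N])$.
\end{lem}
\begin{proof}
A sunflower is a family of distinct sets whose pairwise intersections
all equal one set, the kernel.
For a non-empty set $Y$ of one colour, let $\mathcal F(c,Y)$ be the smallest family
which contains every $\sigma$ such that $(c,\sigma)$ sees $Y$,
and contains the kernel of each sunflower of $jt$ of its members.
It increases with $c$ and decreases with $Y$.
Its minimal members include no such sunflower.
By the sunflower lemma \cite{ER}, their union has at most
$N_0=j(j+1)!(jt)^j$ elements.
Put $N=qN_0+1$.

If $Y$ is not seen by $t$ disjoint sets, then some $I$ with $|I|<jt$
meets all the sets which see $Y$.
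The property of meeting $I$ passes to kernels,
and so $\emptyset\notin\mathcal F(c,Y)$.

Let $E(c)$ have as basis the following pairs $(y,\sigma)$.
Here $y$ is a simplex on the vertices used over $c\times\Delta([N])$,
the set $\sigma\subset[N]$ may be empty,
and for each non-empty colour class $Y$ of $y$ the set $\sigma$ contains
a member of $\mathcal F(c,Y)$.
Give $(y,\sigma)$ degree $\dim y-|\sigma|+1$ and put
\[
\partial(y,\sigma)=(\partial y,\sigma)+\sum_{\nu\notin\sigma}(y,\sigma\cup\{\nu\}).
\]
For fixed $y$, some $\nu\in[N]$ plays no role in the condition on $\sigma$.
Filtering by $\dim y$, we see that $E(c)$ has zero homology.
The elements $\Psi(c)=\sum_{\sigma\neq\emptyset}(\psi(c\times\sigma),\sigma)$
of $E(c)$ satisfy $\partial\Psi(c)=\Psi(\partial c)$.
Hence we can choose inductively $H(c)\in E(c)$ with
$\partial H(c)=\Psi(c)+H(\partial c)$.
Let $\psi'(c)$ be the component of $H(c)$ at $\sigma=\emptyset$.
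It commutes with $\partial$.
For a vertex $c$, the component at $\{\nu\}$ of the equation shows that
$\psi'(c)$ is homologous to $\psi(c\times\nu)$.
So the augmentation is preserved.
\end{proof}

\begin{lem}\label{riesz}
Let $Z$ be a finite subset of a Euclidean space, $k\in\N$ and $r,\theta>0$.
Put $u(z)=\sum_{a\in Z}(|z-a|^2+r^2)^{-k/2}$.
Then $H_n(\{u>\theta\})=0$ for $n\geq k+2$.
\end{lem}
\begin{proof}
The Hessian of a summand is a positive multiple of
$(k+2)\frac{(z-a)(z-a)^T}{|z-a|^2+r^2}-1$.
Its trace on any $(k+2)$-dimensional subspace is negative.
So the Hessian of $-u$ has at most $k+1$ non-positive eigenvalues.
The same holds for a Morse function which is $C^2$-close to $-u$
on the compact set $\{u\geq\theta\}$.
A given cycle in $\{u>\theta\}$ lies in a compact sublevel set of such a function
contained in $\{u>\theta\}$.
This set has the homotopy type of a complex of dimension at most $k+1$.
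\end{proof}

Put $w=D^2$ and $w_1=D^{2.51}$.
Let $\xi$ be a standard Gaussian vector in $\R^D$,
and take integer parts coordinatewise.
For a bounded function $g$ from $\Z^D$ to a Hilbert space, put
$\bar g(x)=\E\,g(\lfloor x+w\xi\rfloor)$ for $x\in\R^D$.
Since $\partial_i\bar g(x)=w^{-1}\E[\xi_ig(\lfloor x+w\xi\rfloor)]$,
Bessel's inequality gives
\begin{equation}\label{bessel}
\sum_i\|\partial_i\bar g(x)\|^2\leq w^{-2}\sup\|g\|^2.
\end{equation}

\begin{lem}\label{sample}
Let $a\in\N$. For large $D$ there is a multiset $\Omega$ of $D^{a+4}$ vectors
in $\Z^D$, of length at most $D^3$, with the following property.
For every $h\in\Z^D$ and every $g$ with $\sup\|g\|\leq1$,
the point $x=h+\lfloor w_1\xi\rfloor$ satisfies
\[
\E\Bigl\|\frac1{|\Omega|}\sum_{\omega\in\Omega}g(x+\omega)-\bar g(x)\Bigr\|^2
\leq D^{-a}.
\]
\end{lem}
\begin{proof}
We may assume $h=0$. Let $\mu$ be the law of $x$.
Let $\gamma$ be the law of $\lfloor w\xi\rfloor$ conditioned to have length
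at most $3w\sqrt D$.
The conditioning has an exponentially small effect.
For $\omega$ in the support of $\gamma$, put
\[
Q_\omega=\{x\mid\|x\|_\infty\leq D^4,\ \mu(x)\leq2\mu(x+\omega)\}.
\]
Since $|\omega|/w_1\leq3D^{-0.01}$, the formula for the Gaussian density gives
$1-\mu(Q_\omega)\leq\exp(-D^{0.01})$.
The operator $T_\omega f(x)=1_{Q_\omega}(x)f(x+\omega)$ on $\ell^2(\mu)$
has norm at most $\sqrt2$.
All the $T_\omega$ are supported on a fixed set of at most $\exp(D^2)$ coordinates.

The matrix Bernstein inequality \cite[Theorem 1.6]{T} says that the mean of
$n$ independent centred $l\times l$ matrices of norm at most $3$
has norm greater than $\lambda\leq1$ with probability at most
$2l\exp(-cn\lambda^2)$, for an absolute constant $c>0$.
So for some sample $\Omega$ of size $D^{a+4}$ from $\gamma$,
the mean of the $T_\omega$ is within $O(D^{-a/2-1})$ of $\int T_\omega\,d\gamma$.
This norm bound also holds on functions with values in a Hilbert space.
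As $g$ is bounded, removing the factors $1_{Q_\omega}$ causes a negligible error.
\end{proof}

We can now prove the theorem.

\begin{proof}[Proof of Theorem \ref{transfer}]
Fix the following integers, which depend only on $q$:
\begin{gather*}
j=q+1,\quad a_1=6q2^q+2,\quad j_2=20(qa_1+q+1),\quad a_2=2j_2+qa_1+q+1,\\
k=20a_2,\quad s=k+2,\quad a_3=2s+a_1+1,\quad t=100a_3+101.
\end{gather*}
Take $N$ from Lemma \ref{overlap} and put $p=s+N-1$.
Take $\Omega$ from Lemma \ref{sample} with $a=a_3+2$.
Asymptotic notation refers to $D\to\infty$ with $q$ and $C$ fixed.
It is uniform in $\Gamma$ and $\Delta$.

\medskip\noindent\emph{Step 1. The graph $\Gamma'$.}
Put $d=(D-1)/2$.
Label the vertices of $\Gamma$ by $(\Delta+1)^3$ labels so that
distinct vertices at distance at most $3$ have different labels.
Embed the $d$-skeleton of the simplex on the labels linearly in $\R^D$,
with disjoint faces more than $2D^6$ apart.
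This gives a map $f$ from the $d$-skeleton of $\Cl\Gamma$ to $\R^D$.
Let $\cY$ be an iterated barycentric subdivision of that skeleton
whose simplices have images of diameter at most $1$.

Consider the pairs $(x,y)$, where $x\in\Z^D$, $y$ is a point of $\cY$
and $|x-f(y)|\leq D^6$.
Identify $(x,y)$ with $(x,y')$ if the supports of $y$ and $y'$ in $\Gamma$ meet.
This relation is transitive.
Indeed, if $(x,y)\sim(x,y')\sim(x,y'')$, the supports of $y$ and $y''$ share a label
and are within distance $3$, so they share a vertex.
Let $U$ be the finite set of classes $[x,y]$.
For a simplex $c$ of $\cY$, the map $x\mapsto[x,y]$, on the points within
$D^6/2$ of $f(c)$, does not depend on $y\in c$.
We call it the chart of $c$.

Consider the sums of at most $(s+1)N$ members of $\Omega$ and one integer vector
with at most $s$ non-zero entries, each of modulus at most $D^4$.
Let $\Sigma$ be the set of differences of two such sums.
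Make $U$ a graph by joining $[x,y]$ to $[x',y]$ when $x-x'\in\Sigma\setminus\{0\}$.
Its degree is at most $|\Sigma|=D^{O(1)}$.
Put $L=\lceil\log D\rceil^2$.
For large $D$ we can assign words in $\{0,1\}^L$ to the points of $U$
so that distinct points at distance at most $2p+4$ get different words.
Let $T$ be the rooted binary tree of height $L$,
with a path of length $L$ attached to each end.
Its leaves correspond to the words.

A vertex of $\Gamma'$ is a tuple $(u_0,\dots,u_p)$.
Each entry is a non-leaf vertex of $T$ or a point of $U$,
and the entries in $U$ form a non-empty clique, repetitions being allowed.
Replacing points of $U$ by their leaves maps $\Gamma'$ to $T^{p+1}$.
Join two distinct tuples if their images are equal or adjacent in every coordinate
and they have the same entry from $U$ in some coordinate.
A neighbour is determined by this coordinate and by its image. This gives (1).
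Define $\pr(u)$ by choosing an entry $[x,y]$ of $u$ and a vertex of the support of $y$.
Adjacent points of $U$ lead to vertices at distance at most $3$, and (2) follows.

For (3), delete the edges of $T$ whose height is in a given residue class modulo $n$.
Each remaining subtree has at most $2^n$ vertices and at most one leaf of $T$.
Partition $\Gamma'$ into the connected components of the inverse images of
products of these subtrees.
The points of $U$ occurring in one part form a connected set carrying
at most $p+1$ words, so these points have distinct words.
Hence the part injects into its product of subtrees.
In each coordinate an edge is affected by at most one residue class.
This proves (3).

For a clique $F$ of $U$ with at most $p+1$ points,
let $T_F$ be the union of the paths from the root to the leaves of $F$.
The cubes of $T_F^{p+1}$ in which some coordinate is a leaf form a complex
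homotopy equivalent to the join of $p+1$ copies of $F$.
This complex is $(p-1)$-connected and has $D^{o(1)}$ cubes.
The vertices of each cube form a clique of $\Gamma'$.
By acyclic carriers there is a chain map from the $p$-skeleton of $\Cl U$
to $\Cl\Gamma'$ which sends $F$ to a sum of $D^{o(1)}$ simplices,
all of whose entries from $U$ lie in $F$.

Now assume the hypothesis of (4), and compose this map with the given state.
The state uses $O(1)$ vertices on each clique, because $\Gamma'$ has bounded degree
and $\rho$ has bounded fibres.
So the composite $\psi_0$ sends each simplex to a sum of $D^{o(1)}$ simplices,
all of which are $(C\log D)$-boxes.
For a clique $F$ of size $O(1)$, let $A(F)$ be the set of vertices used by $\psi_0$
on the faces of $F$.
Then $|A(F)|\leq M$, where $M=D^{o(1)}$.

\medskip\noindent\emph{Step 2. A random map of the $s$-skeleton.}
Let $\cY_s$ be the $s$-skeleton of $\cY$, and put $\ell=\lceil D^{0.55}\rceil$.
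Consider pairs $(v,a)$, where $v$ is a vertex of $\cY$ and $a$ is a probability vector
on the simplices of $\cY_s$ with entries in $\ell^{-1}\Z$.
A set of at most $s+1$ pairs belongs to the flag $c_0<\dots<c_u$ of $\cY_s$ if
every $v$ lies in $c_0$, every $a$ is supported on the flag,
and the vectors $a$ differ by at most $1/\ell$ in each entry.
These sets form a simplicial complex $\cP$.
Apply \eqref{collar}, subdivide the second factor edgewise into simplices of side
$1/\ell$, and triangulate the products.
This gives a chain map $\alpha:C_*(\cY_s)\to C_*(\cP)$.
The chain $\alpha(c)$ is a sum of $O(\ell^{\dim c})$ simplices
belonging to flags that end at $c$.

Order the vertices of $\cP$.
A staircase cell of a simplex of $\cP$ is a product $\tau_1\times\dots\times\tau_D$
of its faces with $\max\tau_i\leq\min\tau_{i+1}$.
A simplex has $O(D^s)$ staircase cells, each of dimension at most $s$.
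Let $\cP'$ be the complex they form, and let $\beta:C_*(\cP)\to C_*(\cP')$
be the iterated Alexander--Whitney diagonal.

To each simplex $c$ of $\cY_s$ attach a standard Gaussian vector $\xi_c$
and uniform samples $S_c(1),\dots,S_c(N)$ from $\Omega$, all independent.
Put
\[
x(v,a)=\lfloor f(v)\rfloor+\Bigl\lfloor w_1\sum_ca_c\xi_c/\|a\|_2\Bigr\rfloor.
\]
The position $x(z)$ of a vertex $z=(z_1,\dots,z_D)$ of $\cP'$ takes its $i$-th
coordinate from $x(z_i)$.
It has the law of $h+\lfloor w_1\xi\rfloor$ for some $h\in\Z^D$.
For a cell $\tau$ of $\cP'$, let $I(\tau)$ be the union of the supports
of the vectors $a$ occurring in $\tau$.
For $\sigma\subset[N]$ and $\iota\in I(\tau)\times\sigma$, put
\[
F(\tau,\sigma,\iota)=\Bigl\{x(z)+\sum_{(c,\nu)\in H}S_c(\nu)\Bigm|
z\text{ is a vertex of }\tau,\ \iota\in H\subset I(\tau)\times\sigma\Bigr\}.
\]
Suppose for the moment that every $\|\xi_c\|_\infty\leq D$.
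Then these sets are cliques of $U$, read in the chart of $c_0$
for any flag to which the simplex under $\tau$ belongs.

Take the pairs $(z,H)$ with $H\neq\emptyset$ as formal vertices,
and let a set of them be a simplex if the sets $H$ have a common element.
For given $(\tau,\sigma)$ this complex is a cone.
Acyclic carriers therefore give a chain map from $\cP'\times\Delta([N])$ to $\Cl U$
which sends $\tau\times\sigma$ to a sum of $O(1)$ faces of the cliques
$F(\tau,\sigma,\iota)$.
Follow it by $\psi_0$.
Then apply Lemma \ref{reduce}, with $j=q+1$ and $\Lambda=D^{o(1)}$,
taking the simplices themselves as boxes.
The resulting map $\psi_1$ satisfies the hypothesis of Lemma \ref{overlap} for
\[
A(\tau,\sigma)=\bigcup_{\tau'\leq\tau,\ \dim\tau'\leq q}\ \bigcup_\iota
A(F(\tau',\sigma,\iota)),
\]
with a radius $r=D^{o(1)}$ which does not depend on the random data.
Let $\psi_2:C_*(\cP')\to C_*(\Delta(\tilde V))$ be given by that lemma.

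\medskip\noindent\emph{Step 3. Fixing the random data.}
Choose unit vectors $\phi(y)$, $y\in\tilde V$, whose inner products are
$\exp(-\operatorname{dist}(y,y')/r)$.
A type $\theta=(E,n)$ consists of an integer $1\leq n\leq(s+1)j$ and a set $E$
of at most $2^q$ integer vectors, each with at most $q$ non-zero entries
of modulus at most $D^4$.
There are at most $D^{a_1-2}$ types.
Fix $c_0$ and work in its chart.
Let $\omega_2,\dots,\omega_n$ be independent uniform samples from $\Omega$,
and let $\Xi$ be the set of their subset sums.
Put
\[
g_\theta(x)=\E\sum_{y\in A(x+E+\Xi)}\phi(y),\qquad
G_\theta(x)=\frac1{|\Omega|}\sum_{\omega\in\Omega}g_\theta(x+\omega),
\]
where $g_\theta(x)$ is taken to be $0$ if $x$ is more than $D^6/4$ from $f(c_0)$.
Then $\|g_\theta\|\leq M$.
Suppose $\dim\tau'\leq q$ and $|\sigma|\leq j$, and fix the Gaussian vectors.
Every point of $F(\tau',\sigma,\iota)$ contains the summand indexed by $\iota$.
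Hence, for a vertex $z$ of $\tau'$ and a suitable type $\theta$,
\begin{equation}\label{mean}
\E\sum_{y\in A(F(\tau',\sigma,\iota))}\phi(y)=G_\theta(x(z)).
\end{equation}

Put $\eta=D^{-0.01}$.
Call a flag $c_0<\dots<c_u$ good if the following hold for
every simplex belonging to it, every ordering of that simplex,
and every staircase cell $\tau$ of it.
Here $x_*$ is the position of the first vertex of the simplex.
\begin{enumerate}
\item[(a)] $\|\xi_{c_l}\|_\infty\leq D$ for all $l$.
\item[(b)] $\|G_\theta(x(z))-\bar g_\theta(x_*)\|\leq\eta/2$
for every vertex $z$ of $\tau$ and every type $\theta$.
\item[(c)] Let $\sigma_1,\dots,\sigma_t$ be disjoint non-empty sets of size at most $j$.
If $y\in A(\tau,\sigma_1)$ is within $2r$ of every $A(\tau,\sigma_l)$, then
$\langle G_\theta(x(z)),\phi(y)\rangle\geq\eta$
for some vertex $z$ of $\tau$ and some $\theta$.
\end{enumerate}
We claim that a flag is good with probability $1-o(1)$.
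Condition (a) is clear.
There are at most $D^{2s+a_1}$ instances of (b) and (c),
so it suffices that each fails, in the presence of (a),
with probability at most $D^{-a_3}$.

For (b), Lemma \ref{sample} gives
$\|G_\theta(x(z))-\bar g_\theta(x(z))\|\leq\eta/4$
outside a set of probability $D^{-a_3-1}$.
Up to vectors of length $O(\sqrt D)$, which are negligible by \eqref{bessel},
the points $x(z)$ and $x_*$ are Gaussian vectors with the same mean.
Their pairs of corresponding coordinates are independent,
with variance $w_1^2$ and correlation $1-O(\ell^{-2})$.
So they can be written as $x'+\zeta$ and $x'+\zeta'$,
with $x',\zeta,\zeta'$ independent.
Here $\zeta$ and $\zeta'$ have the same law, with independent centred Gaussian
coordinates of standard deviation $O(w_1/\ell)=O(wD^{-0.04})$.
Fix $x'$.
By \eqref{bessel} and the Gaussian Poincar\'e inequality,
the distance of $\bar g_\theta(x'+\zeta)$ from its mean has expectation $O(MD^{-0.04})$.
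As a function of a standard Gaussian vector, this distance has
Lipschitz constant $O(MD^{-0.04})$.
By Gaussian concentration it exceeds $\eta/16$ with probability at most
$\exp(-D^{0.01})$. The same holds for $\zeta'$, and (b) follows.

For (c), fix the Gaussian vectors and the samples indexed by $\sigma_1$.
There are $D^{o(1)}$ points $y\in A(\tau,\sigma_1)$.
Take one which violates the conclusion.
By \eqref{mean} and Markov's inequality, it is within $2r$ of $A(\tau,\sigma_l)$
with probability $O(\eta)$, for each $l\geq2$.
These events are independent.
So the probability of failure is at most $D^{o(1)}\eta^{t-1}\leq D^{-a_3}$.
The claim is proved.

Goodness depends only on $c_0$, on $u$ and on the sequence of data attached to the flag.
We now fix the data of the simplices $c$ by induction on $\dim c$.
We require that for each flag $c_0<\dots<c_l=c$ and each $l\leq u\leq s$,
appending $u-l$ independent data produces a bad sequence with probability $o(1)$.
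There are only $O(1)$ requirements at $c$, so by Markov's inequality
they can be met at the cost of a factor $O(1)$ in each dimension.
The case $u=l$ shows that every flag is good.

\medskip\noindent\emph{Step 4. Counting boxes.}
Fix a simplex of $\cP$ and one of its staircase cells $\tau$.
Let $Y$ be a colour class of a simplex of $\psi_2(\tau)$.
By Lemma \ref{overlap}, (c) and (b), the set $Y$ is within $r$ of a point $y$ with
\[
\langle\bar g_\theta(x_*),\phi(y)\rangle\geq\eta/2\qquad\text{for some }\theta.
\]
Now $\bar g_\theta(x_*)$ is the integral of $\phi$ against a positive measure
of mass at most $M$.
The ball of radius $r\log(4M/\eta)$ about such a $y$ has mass at least $\eta/4$.
So for each $\theta$ these points $y$ are covered by at most $4M/\eta$ balls
of twice that radius.
It follows that the simplices of $\psi_2(\tau)$, for all staircase cells $\tau$
of our simplex together, lie in at most $D^{qa_1}$ boxes of diameter $D^{o(1)}$.

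Let $W(c)$ be the set of vertices used by $\psi_2\beta\alpha$ on the faces of $c$.
Its size is $D^{O(1)}$.
For an $n$-simplex $c$ of $\cY_s$, we have shown that the simplices of
$\psi_2\beta\alpha(c)$ lie in a family $\cB(c)$ of $D^{o(1)}$-boxes in $W(c)$ with
\[
|\cB(c)|\leq D^{0.55n+qa_1+1}.
\]
This is at most $D^{0.6(n-q)}$ when $n\geq j_2$.
Apply Lemma \ref{reduce} with $\Lambda=D^{0.6}$.
We obtain a chain map $\psi_3$ on $\cY_s$ such that each simplex of $\psi_3(c)$
lies in $W(c)$ and within $D^{0.6+o(1)}$ of a box in $\cB(c_0)$,
where $c_0\leq c$ and $\dim c_0<j_2$.

\medskip\noindent\emph{Step 5. Extension to $\cY$.}
Write $K=K(D)$.
Choose unit vectors $\phi_{i,m}(v)$ with inner products $e^{-\delta_{i,m}(v,v')}$,
in mutually orthogonal spaces indexed by $(i,m)$.
Put $\Phi(i,v)=K^{-1/2}\sum_m\phi_{i,m}(v)$, so that
\[
\|\Phi(i,v)-\Phi(i,v')\|^2=2d_i(v,v')/K.
\]
Put $r_0=D^{-0.1}$.
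For each box in each $\cB(c_0)$ with $\dim c_0<j_2$,
choose one point from each non-empty colour class.
Then choose an $r_0$-net, of at most $D^q$ points,
in the convex hull of their images under $\Phi$.
For any simplex $c$ of $\cY$, let $Z(c)$ be the union of these nets
over the faces $c_0$ of $c$.
Since $\dim c<D$, we have $|Z(c)|\leq D^{a_2}$.
Let $W(c)$ be the union of the sets $W(c')$ over the faces $c'\in\cY_s$, and put
\[
O(c)=\Bigl\{z\in\operatorname{span}\Phi(W(c))\Bigm|
\sum_{a\in Z(c)}(|z-a|^2+r_0^2)^{-k/2}>(3r_0)^{-k}\Bigr\}.
\]
These sets increase with $c$.
For $c\in\cY_s$, the affine realization of $\psi_3(c)$ through $\Phi$
is within $2r_0$ of $Z(c)$, and hence is a singular chain in $O(c)$.
By Lemma \ref{riesz} and $s=k+2$, this extends to a chain map on all of $\cY$
carried by the sets $O(c)$.

Each $z\in O(c)$ is within $3r_0D^{a_2/k}=o(1)$ of $Z(c)$,
hence of a convex combination $\sum_i\lambda_i\Phi(i,v_i)$ with $(i,v_i)\in W(c)$.
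Choose $i$ with $\lambda_i\geq1/q$.
For some $m$, the component $z_{i,m}$ satisfies
$\|\sqrt Kz_{i,m}-\lambda_i\phi_{i,m}(v_i)\|=o(1)$.
Thus $O(c)$ is covered by the open sets
\[
O_{i,m,v}=\{z\mid z_{i,m}\neq0,\ \|z_{i,m}/\|z_{i,m}\|-\phi_{i,m}(v)\|<1/2\},
\qquad(i,v)\in W(c).
\]
If $O_{i,m,v}$ meets $O_{i,m,v'}$, then $\delta_{i,m}(v,v')<1$.
So the simplices of the nerve are $1$-boxes for the pseudometrics $\delta_{i,m}$.
The Mayer--Vietoris double complex of this cover maps to the singular chains of $O(c)$
by a quasi-isomorphism, and it also maps to the chains of the nerve.
Both maps are natural in $c$.
The mapping cones of the first are acyclic carriers,
so our chain map lifts to the double complexes up to homotopy.
Project it to the nerves and precompose with subdivision.
We obtain a chain map on the $d$-skeleton of $\Cl\Gamma$ whose simplices are $1$-boxes.
Every vertex used over a clique $c$ comes from $\psi_0$ in the chart of
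a simplex of $\cY$ inside $c$.
So its image under $\pr\circ\rho$ is within $6C+4$ of $c$.

\medskip\noindent\emph{Step 6. Extension to $\Cl\Gamma$.}
For large $D$ we have $d\geq qK$.
Suppose that the map is defined on the $n$-skeleton, $n\geq d$,
and that its simplices are $b$-boxes.
The boundary of an $(n+1)$-simplex goes to a cycle on at most $M'$ vertices,
where $M'$ depends only on $q,C,D,\Delta$.
Join two of these vertices if their distance is at most $b$,
and let $\pi$ send each connected component to one of its points.
It maps each simplex onto at most $qK\leq n$ points, so it kills the cycle.
The prism between the identity and $\pi$ then fills the cycle by $M'b$-boxes
on the same vertices.
Since $\dim\Cl\Gamma\leq\Delta$, repeating this proves (4).
\end{proof}

\section{An obstruction theorem}

We now iterate Theorem \ref{transfer}.
Let $\bD=(D_1<\dots<D_n)$ be a sequence of odd integers, possibly empty.
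Put $q_0=1$ and $q_l=q_{l-1}K(D_l)$.
For $N\in\N$, let $\Gamma_n$ be the graph on $\{0,\dots,N\}^{q_n}$
in which points at $\ell^\infty$-distance $1$ are joined.
Obtain $\Gamma_{l-1}$ from $\Gamma_l$ by Theorem \ref{transfer} with
$q=q_{l-1}$ and $D=D_l$.
As the degree bound for $\Gamma_l$ use
\[
\Delta_l=\max\{3^{q_l},(p(q_l)+1)4^{p(q_l)+1}\}.
\]
Write $\Gamma(\bD,N)=\Gamma_0$, and call $D_1,\dots,D_n$ its parameters.
The degrees of all these graphs are at most $\Delta_0$.
The projection $\Gamma_0\to\Gamma_l$ is $6^l$-Lipschitz,
and its fibres are bounded in terms of $D_1,\dots,D_l$.

All parameters will be taken from a sequence $D(1)<D(2)<\cdots$, chosen as follows.
Let $b(i)$ be the maximum of $6^n(p(q_n)+1+q_n)$ over the sequences $\bD$
taken from $D(1),\dots,D(i)$.
With $D(0)=1$, choose an odd $D(i+1)$ which exceeds $D_0(q_n)$
for all these sequences and satisfies
\begin{equation}\label{sparse}
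\log D(i+1)\geq(i+1)(b(i)+D(i)).
\end{equation}

\begin{lem}\label{cuts}
Let $i,K\in\N$.
Consider the graphs $\Gamma(\bD,N)$ in which every parameter $D\geq D(i)$
satisfies $\log D\geq K$.
Their disjoint union has $K$ bounded partitions such that
each edge is cut by at most $b(i-1)$ of them.
\end{lem}
\begin{proof}
Let $D_1,\dots,D_l$ be the parameters smaller than $D(i)$.
There are finitely many possibilities for them.
If there is a further parameter, partition $\Gamma_l$ by Theorem \ref{transfer} (3).
Otherwise $\Gamma_l$ is a grid, and we cut it along the coordinate hyperplanes
in one residue class modulo $K$.
Pull these $K$ partitions back to $\Gamma_0$ and pass to connected components.
An edge of $\Gamma_0$ projects to a path of length at most $6^l$,
which gives the bound.
\end{proof}

Two cases will be used.
We may take $K=\lfloor\log D(i)\rfloor$ for all the graphs,
and then $b(i-1)/K\to0$ by \eqref{sparse}. This will give amenability.
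We may take $K=K(D(i))$ for the graphs which do not have $D(i)$ as a parameter.
The next theorem shows how different the graphs which do have it are.

\begin{thm}\label{obstruction}
Let $A$ be an infinite subset of $\{D(i)\mid i\in\N\}$.
Let $V$ be the disjoint union of all $\Gamma(\bD,N)$ with parameters in $A$.
There are no families $\mathcal T_1,\mathcal T_2,\dots$ of sets of edges of $V$
which satisfy both of the following.
\begin{enumerate}
\item If $k_1<k_2<\cdots$ and $B_l\in\mathcal T_{k_l}$,
then $B_1\cap\dots\cap B_l=\emptyset$ for some $l$.
\item For every $k$ and $\ep>0$ there are arbitrarily large $D\in A$
for which we can find $B\in\mathcal T_k$ and $K(D)$ bounded partitions of $V$
such that each edge outside $B$ is cut by at most $\ep\log D$ of them.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that such families exist.
A history is a finite sequence of pairs $(k,B)$, with $B\in\mathcal T_k$
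and $k$ strictly increasing.
By (1), the histories whose sets have a common edge form a well-founded tree,
and so they have ordinal ranks.
For an edge $e$ and any history $H$, let $f(e,H)$ be the rank of the subsequence
of those terms whose set contains $e$.
For fixed $H$ this takes finitely many values.
It does not increase when $H$ is extended.

A context is a pair $\kappa=(\bD,C)$, with $\bD=(D_1,\dots,D_n)$ taken from $A$.
A set $\cD$ of admissible pseudometrics on $V$ controls $\kappa$ if
we can list $q_n$ of its members, repetitions allowed, with the following property.
For each graph in $V$ whose parameters begin with $\bD$, there is a $(C,C)$-state
over its $\Gamma_n$ for this list, restricted to that graph.

Theorem \ref{transfer} has the following consequence.
For each context $\kappa$ and all large $D\in A$, there is a context $\kappa'$
such that, for any admissible $\delta_1,\dots,\delta_K$ with $K=K(D)$ and for
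\begin{equation}\label{average}
\delta=\frac1{\log D}\sum_{m=1}^K(1-e^{-\delta_m}),
\end{equation}
we have
\begin{equation}\label{refine}
\cD\cup\{\delta\}\text{ controls }\kappa
\quad\Longrightarrow\quad
\cD\cup\{\delta_1,\dots,\delta_K\}\text{ controls }\kappa'.
\end{equation}
Indeed, append $D$ to $\bD$.
For a colour $i$ carrying $\delta$, use $\delta_{i,m}=\delta_m$.
For a colour carrying another pseudometric $\delta'$, use $\delta_{i,m}=\delta'/K$.
Then multiply the resulting constant by $K$.
Note that $\kappa'$ does not depend on the pseudometrics.

We prove the following claim by induction on the ordinal $\beta$.
Given a context $\kappa$, a history $H$ and $\ep>0$,
there are a context $\kappa'$, an extension $H'$ of $H$, an admissible $\delta$
and a finite set $\mathcal L$ of pseudometrics $\delta_P$ of bounded partitions,
such that the following hold.
\begin{enumerate}
\item[(i)] If the ends of an edge $e$ have $\delta$-distance greater than $\ep$,
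then $f(e,H)\geq f(e,H')+\omega^\beta$.
\item[(ii)] For every $\cD$, if $\cD\cup\{\delta\}$ controls $\kappa$,
then $\cD\cup\mathcal L$ controls $\kappa'$.
\end{enumerate}

For $\beta=0$, take $k$ larger than the indices in $H$.
By (2) choose $B$, partitions $P_m$, and a $D$ large enough for \eqref{refine}.
Append $(k,B)$ to $H$, and define $\delta$ by \eqref{average} with
$\delta_m=\delta_{P_m}$.
An edge of $\delta$-length greater than $\ep$ lies in $B$, so its rank drops.

Let $\beta>0$.
Write each value of $f(\cdot,H)$ as $\omega^\beta\lambda+\zeta$ with $\zeta<\omega^\beta$.
Choose $\beta'<\beta$ and $l\in\N$ such that all these $\zeta$ are less than
$\omega^{\beta'}l$.
Choose $D\in A$ with $\ep\log D\geq l+1$ and large enough for \eqref{refine}.
Let $\kappa_0$ be the resulting context, and put $K=K(D)$ and $H_0=H$.
For $m=1,\dots,K$ in turn, apply the claim for $\beta'$ to
$(\kappa_{m-1},H_{m-1},1/K)$, obtaining $\kappa_m,H_m,\delta_m,\mathcal L_m$.
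Define $\delta$ by \eqref{average}.
Put $\kappa'=\kappa_K$, $H'=H_K$ and $\mathcal L=\bigcup_m\mathcal L_m$.
Then (ii) follows from \eqref{refine}, by replacing the $\delta_m$ one after another.
If $e$ has $\delta$-length greater than $\ep$, then its $\delta_m$-length
exceeds $1/K$ for at least $l$ values of $m$. Hence
\[
\omega^\beta\lambda+\zeta=f(e,H)\geq f(e,H')+\omega^{\beta'}l.
\]
This forces $f(e,H')<\omega^\beta\lambda$, and so
$f(e,H')+\omega^\beta\leq\omega^\beta\lambda$.
The claim is proved.

Apply it to the empty history, to $\kappa=(\emptyset,1)$ and to $\ep=1$,
with $\omega^\beta$ larger than the rank of the tree.
By (i), all edges have $\delta$-length at most $1$.
So the identity chain map shows that $\{\delta\}$ controls $\kappa$.
By (ii), $\mathcal L$ controls some context $(\bD,C)$.

Take the corresponding state for $\Gamma(\bD,N)$.
It lies over the grid $\{0,\dots,N\}^q$, where $q=q_n$ is also the number of colours.
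Each colour carries a bounded partition.
Choose one point in each part, and send a vertex $(i,v)$ to the projection
of the chosen point of its part.
Every simplex of the state then has at most $q$ distinct images.
So we get a chain map from the clique complex of the grid to affine chains in $\R^q$
which vanishes in degree $q$.
Its displacement is bounded independently of $N$.
It sends the boundary of the triangulated cube $[0,N]^q$ to zero.
But for large $N$, the image of that boundary is homologous to the boundary itself
in the complement of the centre, where its class is non-zero.
This is a contradiction.
\end{proof}

\section{A non-classification theorem}

In this section we prove the main theorem.
We use the following case of \cite[Lemma 4.15]{GPS2}.
Let $R$ be a minimal AF relation on a Cantor set $X$.
Let $Y_1,Y_2$ be closed $R$-thin sets on which $R$ is trivial
(so that they are $R$-\'etale).
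Then every homeomorphism $Y_1\to Y_2$ extends to a homeomorphism $h$ of $X$
with $h\times h(R)=R$.

We begin by compactifying the graphs.
Enumerate the finite binary words, and let $D_w=D(i)$ if $w$ is the $i$-th word.
For $t\in\{0,1\}^\N$ put $A_t=\{D_w\mid w\text{ is a prefix of }t\}$.
For each word $w$ take one copy, labelled $w$, of each $\Gamma(\bD,N)$ with
$N\leq|w|$ whose parameters are among the $D_v$, $v$ a prefix of $w$.
Let $V_*$ be the disjoint union of all these copies.
A finite colouring of the edges gives an action on $V_*$ of a free product $G$
of finitely many groups of order two, whose generators give exactly the edges.

Take a countable $G$-invariant Boolean algebra of subsets of $V_*$ containing:
\begin{itemize}
\item the finite sets and, for each word $v$, the union of the graphs
whose label begins with $v$;
\item for each $g\in G$, its fixed point set, and a finite partition of the
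complement into sets $B$ with $gB\cap B=\emptyset$;
\item for each $g\in G$ and each partition in Lemma \ref{cuts}, the set of $v$
such that $v$ and $gv$ are in the same part.
\end{itemize}
(On graphs to which the lemma does not apply, use the partition into points.)
Let $Z_*$ be the Stone space. It contains $V_*$ as a dense set of isolated points.
The group $G$ acts on $Z_*$ with clopen fixed point sets.
The partitions extend to compact open subrelations of the orbit relation,
and the bounds on cuts persist by density.
The labels define a continuous $G$-invariant map
$\tau:Z_*\setminus V_*\to\{0,1\}^\N$.

\begin{lem}\label{fibre}
For each non-empty closed $F\subset\{0,1\}^\N$ there is a closed $G$-invariant set
$Z_F\subset Z_*$ which satisfies the following.
\begin{enumerate}
\item $Z_F$ is the closure of a union of graphs of $V_*$,
and $Z_F\setminus V_*=\tau^{-1}(F)$.
\item If $t\in F$, every $\Gamma(\bD,N)$ with parameters in $A_t$ has a copy in $Z_F$.
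\item If $t\notin F$, only finitely many members of $A_t$ are parameters
of graphs in $Z_F$.
\end{enumerate}
\end{lem}
\begin{proof}
Take all graphs whose label is a prefix of a point of $F$.
For each $n$ add finitely many graphs whose labels agree with points of $F$
in the first $n$ letters, and whose union comes within $1/n$
of every point of $\tau^{-1}(F)$.
Then (1) and (2) hold.
If $t\notin F$, a long enough prefix of $t$ begins the labels of
only finitely many chosen graphs. This gives (3).
\end{proof}

\begin{thm}\label{main}
Let $F_1,F_2,\dots$ be non-empty closed subsets of $\{0,1\}^\N$,
and put $S_J=\bigcup_{j\in J}F_j$ for $J\subset\N$.
There are a uniquely ergodic minimal AF relation $R$ on a Cantor set $X$,
a closed $R$-thin set $Y$ on which $R$ is trivial,
and \'etale relations $Q_J$ on $Y$, such that the relations $R_J=R\vee Q_J$
satisfy the following.
\begin{enumerate}
\item $R_J$ has an \'etale topology in which $R$ is open.
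It is minimal, amenable and almost finite,
and it has the same unique invariant probability measure as $R$.
\item If $h:X\to X$ is continuous and injective and $h\times h(R_J)\subset R_{J'}$,
then $S_J\subset S_{J'}$.
\item $R_J$ is orbit equivalent to $R_{J'}$ if and only if $S_J=S_{J'}$.
\item $R_J$ is affable if and only if $J$ is empty.
\end{enumerate}
\end{thm}
\begin{proof}
Let $Z$ be the one-point compactification of the disjoint union of copies
$Z_{j,l}$ of $Z_{F_j}$, for $j,l\in\N$.
Let a separate copy of $G$ act on each $Z_{j,l}$, trivially elsewhere.
Let $G_J$ be the direct sum of the copies with $j\in J$.
All fixed point sets are clopen.
Enumerate the finite graphs in $Z$ as $\Theta_1,\Theta_2,\dots$, and put
\[
Z_n=Z\setminus(\Theta_1\cup\dots\cup\Theta_n),\qquad Y=\bigcap_nZ_n.
\]
Let $Q_J$ be the orbit relation of $G_J$ on $Y$.

Choose finite clopen partitions $\mathcal A_n$ of $Z_n$, with $\mathcal A_0=\{Z\}$.
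We require that their mesh tends to zero and that each atom of $\mathcal A_n$
lies in an atom of $\mathcal A_{n-1}$.
Form a Bratteli diagram with vertex sets $\mathcal A_n$.
There is a tree edge from $a\in\mathcal A_{n-1}$ to $b\in\mathcal A_n$ when $b\subset a$.
For each $z\in\Theta_n$ and $b\in\mathcal A_n$, there is an exit edge $(z,b)$
from the atom containing $z$ to $b$.
Let $X$ be the path space and $R$ the tail relation.
Every atom contains a point of some later $\Theta_n$, so $R$ is minimal.
As $X$ is infinite, it is a Cantor set.
Identify $Y$ with the set of paths consisting of tree edges.
Then $R|Y$ is trivial.

An invariant probability measure gives a common mass $m(b)$ to the cylinders ending at $b$.
Put $M_n=\sum_{b\in\mathcal A_n}m(b)$.
Then $M_0=1$ and $M_{n-1}=(1+|\Theta_n|)M_n$.
So the $M_n$ are determined and tend to zero, and $Y$ is thin.
Also $m(a)=\sum_{k>n}|\Theta_k\cap a|M_k$ for $a\in\mathcal A_n$.
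Thus $R$ is uniquely ergodic.

Define a continuous map $\theta:X\to Z$ by $\theta(y)=y$ on $Y$,
and by $\theta(x)=z$ if the first exit edge of $x$ is $(z,b)$.
An element $\gamma$ of $G_J$ acts on such a path by replacing this edge with
$(\gamma z,b)$ and adjusting the preceding tree edges.
Together with the action on $Y$, this is a continuous action on $X$.
The map $\theta$ is equivariant and preserves stabilizers,
and off $Y$ the orbits lie in $R$-classes.

Let $r_k:X\to X$ replace the first $k$ edges of a path with the tree path
to the same vertex.
Let $C_k^J$ be the set of pairs $(x,x')$ with $r_k(x')=\gamma r_k(x)$,
where $\gamma$ is a word of length at most $k$ in the generators belonging to
the $Z_{j,l}$ with $j\in J$ and $j,l\leq k$.
These compact sets increase with $k$, and their union is $R_J$.
Prescribing $\gamma$ and the first $k$ edges of $x$ and $x'$ gives
the graph of a homeomorphism between clopen sets.
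It is locally of the same form at level $k+1$.
Since fixed point sets are open, two such graphs which meet agree near the common point.
So these graphs define an \'etale topology on $R_J$,
in which $R$ and all $C_k^J$ are open.

Suppose that Lemma \ref{cuts} applies, for given $i$ and $K$, to all the graphs
in the pieces $Z_{j,l}$ with $j\in J$ and $j,l\leq k$.
Lift its partitions through $\theta$ to the orbits in $X$, and pull them back by $r_k$.
We obtain compact open subrelations $E_1,\dots,E_K$ of $R_J$ such that
\begin{equation}\label{most}
\text{each pair in }C_k^J\text{ belongs to all but at most }k\,b(i-1)\text{ of the }E_m.
\end{equation}

\emph{Proof of (1).}
Take $K=\lfloor\log D(i)\rfloor$ in \eqref{most}, and let $m_x$ be the mean of
the uniform measures on the classes $E_m[x]$.
Letting $i\to\infty$ shows that $R_J$ is amenable.
For $n\geq k$, consider the compact open subrelation of $R$
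defined by agreement after level $n$.
A point $x$ can have a $C_k^J$-neighbour outside its class only if
$r_k(x)=r_n(x)$.
The number of such points in a class is bounded in terms of $k$,
while the sizes of the classes tend uniformly to infinity with $n$.
Hence $R_J$ is almost finite.
It contains $R$ and agrees with $R$ off the null set $R[Y]$.
The remaining assertions follow.

\emph{Proof of (2).}
Suppose that $t\in S_J\setminus S_{J'}$.
Let $V$ be the graph of Theorem \ref{obstruction} for $A=A_t$.
By Lemma \ref{fibre} (2), it has a copy in some $Z_{j,1}$ with $j\in J$.
Lift this copy equivariantly to $X$, by fixing one continuation after the exit edge
for each finite graph.
Follow the lift by $h$ to get $\phi:V\to X$.
The images of the edges lie in a compact subset of $X\times X$ contained in $R_{J'}$.
For each $n$, the images of the pairs of distinct vertices at distance at most $n$
lie in a compact set which misses the diagonal.
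This is because fixed point sets are clopen and $h$ is injective.

Orient the edges and fix a metric on $X\times X$.
Let $\mathcal T_k$ consist of the sets
\[
B_{k,\eta}=\{e\mid\operatorname{dist}(\phi(e),C_k^{J'})\geq\eta\},\qquad\eta>0.
\]
If condition (1) of Theorem \ref{obstruction} failed, compactness would give
a pair in $R_{J'}$ outside infinitely many of the $C_k^{J'}$.
This is impossible.

To verify condition (2), fix $k$ and $\ep$.
Let $D=D(i)\in A_t$ be large.
By Lemma \ref{fibre} (3), it is not a parameter in any $Z_{j,l}$
with $j\in J'$ and $j\leq k$.
So \eqref{most} holds for $J'$ with $K=K(D)$,
and $k\,b(i-1)\leq\ep\log D$ by \eqref{sparse}.
Let $P_m$ be the partition of $V$ into the components of the graph of those edges $e$
with $\operatorname{dist}(\phi(e),E_m)<\eta$.
Let $n$ bound the sizes of the $E_m$-classes.
For small $\eta$, the parts of $P_m$ have at most $n$ points.
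Otherwise take connected sets of $n+1$ vertices for $\eta\to0$ and pass to a limit.
The limit points are distinct and lie in one $E_m$-class, which is absurd.
An edge outside $B_{k,\eta}$ is within $\eta$ of a pair in $C_k^{J'}$.
By \eqref{most}, it is cut by at most $\ep\log D$ of the $P_m$.
This contradicts Theorem \ref{obstruction}.

\emph{Proof of (4).}
Clearly $R_\emptyset=R$.
Suppose that $J\neq\emptyset$ and that $h$ carries $R_J$ onto an AF relation
$\bigcup_kR'_k$, where the $R'_k$ are increasing compact subrelations.
Take any $t\in S_J$ and repeat the last argument,
with $R'_k$ in place of $C_k^{J'}$ and of every $E_m$.
We reach the same contradiction.

\emph{Proof of (3).}
One implication follows from (2).
Assume that $S_J=S_{J'}\neq\emptyset$.
Call two countable disjoint unions of compact subsets of $\{0,1\}^\N$
equidecomposable, written $\approx$, if they can be partitioned into countably many
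compact pieces which correspond bijectively and are equal as subsets of $\{0,1\}^\N$.
This is an equivalence relation.
Put $B_J=\bigsqcup_{j\in J,\,l\in\N}F_j$.

A difference of compact subsets of $\{0,1\}^\N$ is a countable disjoint union
of compact sets.
So each $F_j$ with $j\in J$ is a disjoint union of countably many compact sets,
each contained in some $F_{j'}$ with $j'\in J'$.
Using a separate copy of $F_{j'}$ for each piece,
we get $B_{J'}\approx B_J\sqcup B$ for some $B$.
Since $B_J\approx B_J\sqcup B_J$, this gives $B_{J'}\approx B_J\sqcup B_{J'}$.
By symmetry, $B_J\approx B_{J'}$.

Take inverse images under $\tau$.
The part of $Y$ in the pieces $Z_{j,l}$ with $j\in J$ is partitioned into compact
$Q_J$-invariant sets $W_1,W_2,\dots$.
The corresponding part for $J'$ is partitioned into sets $W'_1,W'_2,\dots$.
There are homeomorphisms $W_n\to W'_n$ carrying $Q_J$ to $Q_{J'}$.

Choose clopen neighbourhoods $O_n$ in $X$ shrinking to the point $\infty\in Y$.
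By minimality and compactness there is a continuous map $W_n\to O_n$
whose graph lies in $R$.
Since $R|Y$ is trivial, these maps are injective, and their images are disjoint
and miss $\infty$.
Let $Y_1$ be the union of the images and $\{\infty\}$.
It is closed, and $R|Y_1$ is trivial.
It is thin because it lies in $R[Y]$.
Moving $Q_J$ to $Y_1$ by these maps does not change $R\vee Q_J$.
Construct $Y_2$ from the $W'_n$ in the same way.
We obtain a homeomorphism $Y_1\to Y_2$ carrying the copy of $Q_J$ to that of $Q_{J'}$.
By \cite[Lemma 4.15]{GPS2} it extends to a homeomorphism of $X$ preserving $R$.
This homeomorphism carries $R_J$ onto $R_{J'}$.
\end{proof}

The relation $R_J$ is generated by $R$ and by those members of a fixed sequence
of homeomorphisms which are selected by $J$.
So $J\mapsto R_J$ is a Borel family in the usual codings of \'etale relations.
All $R_J$ have the same group $D_m$.

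\begin{cor}\label{cor}
For a suitable sequence $(F_j)$, the following hold.
\begin{enumerate}
\item The relations $R_J$ fall into continuum many orbit equivalence classes.
\item The set of $J$ for which $R_J$ is orbit equivalent to $R_\N$
is complete coanalytic.
\end{enumerate}
Consequently, orbit equivalence of uniquely ergodic, minimal, amenable,
almost finite \'etale relations on a Cantor set is not Borel reducible to
any analytic equivalence relation.
\end{cor}
\begin{proof}
Let $(F_j)$ list the cylinder sets and the singletons of eventually zero sequences.
Different sets of singletons have different unions, which gives (1).
The set in (2) is $\{J\mid S_J=\{0,1\}^\N\}$, and so it is coanalytic.
For a tree $T$ of finite sequences of non-negative integers, let $J_T$ index
all the singletons, together with the cylinders of the words
$0^{n_1}1\cdots0^{n_k}1$ such that $(n_1,\dots,n_k)\notin T$.
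The map $T\mapsto J_T$ is continuous, and $S_{J_T}=\{0,1\}^\N$
exactly when $T$ has no infinite branch.
The set of such trees is complete coanalytic, hence not analytic
(\cite[Theorem 27.1]{K}).
A Borel reduction to an analytic equivalence relation would make the set in (2) analytic.
\end{proof}

\end{document}
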